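\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{main}{Theorem}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem*{question}{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Denjoy--Sacksteder problem]{Transversely holomorphic foliations\\
and the Denjoy--Sacksteder problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exceptional minimal sets of transversely holomorphic foliations of complex
codimension one are studied. A transversely Cantor minimal set with a transverse
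invariant measure is shown to be a solenoid. On a closed manifold this gives the
complex counterpart of Sacksteder's theorem: every other transversely Cantor
minimal set contains a loop with hyperbolic holonomy. Minimal sets of
Sierpi\'nski carpet type are shown to carry no invariant measure, and all
exceptional minimal sets other than solenoids to be transversely uniformly
perfect.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

By the Denjoy--Sacksteder problem we mean the following question.

\smallskip
\emph{Let $\M$ be a minimal set of a foliation which meets the transversals in
Cantor sets. Must a leaf of $\M$ contain a loop with hyperbolic holonomy? If no
leaf does, what can the dynamics on $\M$ be?}
\smallskip

For $C^2$ foliations of real codimension one such a loop always exists. This is
Sacksteder's extension \cite{Sa} of Denjoy's theorem \cite{De}. In real
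codimension two no amount of smoothness helps, since the horseshoe of an analytic
diffeomorphism contains every minimal subshift on two symbols. See \cite{Hu} for
the general question of which transversely Cantor laminations occur as minimal
sets.

Between these cases lie the transversely holomorphic foliations of complex
codimension one. Here a holonomy germ $h$ at a fixed point $a$ is hyperbolic if
$|h'(a)|\ne1$. Deroin and Kleptsyn \cite[Corollary 1.3]{DK} proved that a minimal
set of such a foliation of a closed manifold contains a loop with hyperbolic
holonomy or carries a transverse invariant measure. What remained was to understand
the second case. Ghys \cite{Gh1} conjectured that a diffuse invariant measure
forces the foliation to be Riemannian; see also \cite[\S1.1]{DK}. The known
results in this direction use a global structure. They concern transversely
affine foliations \cite{Gh1}, flows on closed $3$-manifolds \cite{Br,Gh2}, and
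holomorphic foliations of compact K\"ahler manifolds \cite{To}.

In this paper the Denjoy--Sacksteder problem is solved without such assumptions.
We call a transversely Cantor minimal set a \emph{solenoid} if its holonomy is
equicontinuous. By \cite{CH}, it is then an inverse limit of finite coverings of
a closed manifold.

\begin{main}\label{T1}
Let $\M$ be a transversely Cantor minimal set of a transversely holomorphic
foliation of complex codimension one on a closed manifold. Then exactly one of
the following holds: a leaf of $\M$ contains a loop with hyperbolic holonomy, or
$\M$ is a solenoid.
\end{main}

\subsection{Overview of main results}
All foliations below are smooth and transversely holomorphic of complex
codimension one. A minimal set is a non-empty compact union of leaves, each of
which is dense in it. It is \emph{exceptional} if it is neither open nor a single
leaf. In the next three theorems the ambient manifold need not be compact. In
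particular, they apply to the regular part of a singular holomorphic foliation.

In view of \cite{DK}, the content of Theorem \ref{T1} is

\begin{main}\label{T2}
A transversely Cantor minimal set which carries a transverse invariant measure is
a solenoid.
\end{main}

Thus the suspension of a Denjoy minimal set, or of any infinite minimal subshift
over $\mathbb Z^d$, is never a minimal set of such a foliation. The theorem is
sharp, since every odometer is realized by a univalent map (Corollary \ref{odo}).

Sacksteder's proof controls the distortion of holonomy maps by the total length
of disjoint intervals. In the plane one only has areas, and the complement of a
Cantor set has no gaps to follow. We therefore never estimate a long composition
of holonomy maps. Instead we construct geometric quantities whose failure to be
invariant under the generators, summed over all places, is small. Some level is
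then crossed nowhere, and the combinatorial structure defined by this level is
\emph{exactly} invariant.

The first such quantity is the length of short closed geodesics in the hyperbolic
metric on the complement of $\M$ in a transversal. It leads to

\begin{main}\label{T3}
An exceptional minimal set which is not a solenoid is transversely uniformly
perfect. That is, if $K$ is its trace on a transverse disc and $L\subset K$ is
compact, then there is $c>0$ such that $K$ meets $\{cr\le|w-a|\le r\}$ for all
$a\in L$ and $0<r<c$.
\end{main}

The corresponding statements for finitely generated Kleinian groups and for
rational maps are proved in \cite{Po} and \cite{MR}.

The second quantity uses the invariant measure. We puncture the transversal at a
large random sample of points drawn from it and take the expected hyperbolic
area density. Its sublevel sets yield Theorem \ref{T2}. They also exclude
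Denjoy-type examples with wandering discs, in the spirit of \cite{NS} but with no
assumption of bounded geometry.

\begin{main}\label{T4}
An exceptional minimal set which is transversely a Sierpi\'nski carpet, or more
generally is of carpet type (Definition \ref{carpet}), carries no transverse
invariant measure. On a closed manifold it therefore contains a loop with
hyperbolic holonomy.
\end{main}

The comparison of hyperbolic areas with a bound independent of the punctures
(Lemma \ref{compare}) is a version of the estimate introduced by Ye \cite{Ye} for
the study of wandering domains of a single map; see also \cite{PRW,DPU}. We
include its short proof.

Section 1 fixes the notation. Theorem \ref{T3} is proved in Section 2. Random
punctures are studied in Section 3, and Section 4 contains the proofs of Theorems
\ref{T1}, \ref{T2} and \ref{T4}. We do not prove Ghys's conjecture itself. The part
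of it which remains open for Cantor minimal sets is stated at the end.

\section{Holonomy and the hyperbolic metric of the complement}

\subsection{Elementary germs and block systems}
Let $\M$ be an exceptional minimal set. For a disc $D$ we denote by $sD$ the
concentric disc with $s$ times the radius. The unit disc is $\DD$.

Choose finitely many foliated charts $B_j\times T_j$, each relatively compact in
a larger chart, where the $T_j\subset\C$ are discs of radius $1$ with disjoint
closures. Choose closed balls $B_j'\subset B_j$ and $s<1$ so that the interiors
of the boxes $B_j'\times s\overline T_j$ cover $\M$. We are free to increase $s$.
Let $T=\bigcup T_j$, let $K\subset T$ be the trace of $\M$, and set
\[
K^0=K\cap\bigcup s\overline T_j,\qquad \Omega=T\setminus K,\qquad
V_\delta=\{w\in\Omega:\dist(w,K)<\delta\}.
\]
The symbols $\dist$ and $\diam$ always refer to the Euclidean metric.

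A point of $\M$ which lies in two closed boxes determines the germ of a change of
transverse coordinate, taking a point of $K^0$ to a point of $K^0$. We call such
germs \emph{elementary}. Every holonomy germ between points of $K^0$ is a
composition of elementary germs. We shall use the following properties.

\begin{itemize}
\item[(S1)] $K$ is closed and nowhere dense in $T$ and has no isolated points.
The set $K^0$ is compact.
\item[(S2)] The inverse of an elementary germ is elementary. There is a finite
set $G$ of maps $g$, each univalent near a closed disc $\overline D_g\subset T$,
such that $g(\overline D_g)\subset T$ and $g(K\cap D_g)=K\cap g(D_g)$. Every
elementary germ is the germ $(g,a)$ of some $g\in G$ at a point
$a\in K^0\cap\frac14D_g$.
\item[(S3)] A non-empty subset of $K^0$ which is invariant under elementary germs
and is relatively open or closed is equal to $K^0$.
\end{itemize}

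Indeed, by minimality an interior point of $K$ would make $\M$ open, and an
isolated point would make it a compact leaf. Property (S2) follows from
compactness, with holonomy maps as the $g$. For (S3), note that every orbit in
$K^0$ meets $\bigcup sT_j$ and is dense in $K\cap\bigcup sT_j$. This settles the
open case, and the closed case follows by taking complements.

A transverse invariant measure on $\M$ gives a finite measure $\mu$ on $T$ which
is preserved by every $g\in G$. Its support is $K$ by minimality. It has no atoms
because all orbits are infinite.

\begin{defi}
A \emph{block system} is a finite family of disjoint compact open subsets of $K$,
called \emph{blocks}, with the following properties. Every block meets $K^0$, and
the blocks cover $K^0$. If $(g,a)$ is an elementary germ and $A$ is the block
containing $a$, then $A\subset D_g$ and $g(A)$ is a block. The \emph{mesh} is the
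largest diameter of a block.
\end{defi}

If block systems of arbitrarily small mesh exist, then $\M$ is a solenoid. Indeed,
$K^0$ is then totally disconnected, and every composition of elementary germs
extends to a map of a whole block onto a block.

\subsection{Comparison of hyperbolic metrics}
For a bounded open set $U\subset\C$ let $\lambda_U|dw|$ be the complete metric of
curvature $-1$ on each component, so that $\Delta\log\lambda_U=\lambda_U^2$. We
write $\lambda=\lambda_\Omega$, and denote by $d$, $B(w,r)$ and
$dA=\lambda^2\,dx\,dy$ the distance, balls and area element of this metric. Note
that $\lambda\ge2$ and that $\lambda\to\infty$ at $K$.

The theorems of Montel and Hurwitz imply the following.

\begin{itemize}
\item[$(*)$] If holomorphic maps $\pi_n:\DD\to T$ omit points $a_n$ and
$\pi_n(0)-a_n\to0$, then $\pi_n-a_n\to0$ locally uniformly.
\end{itemize}

In particular, for fixed $r$ the Euclidean diameter of $B(w,r)$, $w\in V_\delta$,
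tends to $0$ uniformly as $\delta\to0$.

Let $D$ be one of the domains $D_g$ or $g(D_g)$, and let $P$ be a closed subset of
$K$. Define
\[
E_{D,P}=\log\frac{\lambda_{D\setminus P}}{\lambda_{T\setminus P}}
\quad\text{on }D\setminus P,\qquad
F_{D,P}=\frac{\lambda_{D\setminus P}^2-\lambda_{T\setminus P}^2}{\lambda^2}
\quad\text{on }D\setminus K,
\]
and extend $E_{D,P}$ by zero to $D\cap P$. Both functions are non-negative by the
Schwarz lemma. We abbreviate $E_D=E_{D,K}$, so that
$F_{D,K}=e^{2E_D}-1\ge2E_D$.

\begin{lem}\label{compare}
Let $L\subset D$ be compact.
\begin{itemize}
\item[i)] $E_{D,P}$ is bounded on $L$ uniformly in $P$. Moreover,
$E_{D,P}(w)\to0$ as $\dist(w,P)\to0$, uniformly in $P$ and $w\in L$.
\item[ii)] $E_{D,P}$ is continuous and subharmonic on $D$, and for every
$\varphi\in C^\infty_c(D)$ with $\varphi\ge0$
\begin{equation}\label{green}
\int_{\Omega}\varphi\,F_{D,P}\,dA\le\int_D E_{D,P}\,\Delta\varphi\,dx\,dy .
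\end{equation}
In particular, $F_{D,K}$ and $E_D$ are $dA$-integrable on $L\setminus K$.
\item[iii)] If $P_n$ is an increasing sequence with union dense in $K$, then
$\lambda_{T\setminus P_n}\nearrow\lambda$ on $\Omega$ and $E_{D,P_n}\to E_D$
pointwise on $D$.
\end{itemize}
\end{lem}

\begin{proof}
i) Let $\pi:\DD\to T\setminus P$ be the universal covering of a component, with
$\pi(0)=w\in L$. If $\pi(r\DD)\subset D$, then $E_{D,P}(w)\le-\log r$ by the
Schwarz lemma. Since $T$ is bounded, this holds with some $r>0$ depending only on
$L$ and $D$. By $(*)$ it holds with $r$ close to $1$ when $w$ is close to $P$.

ii) Continuity follows from i). Outside $P$ we have
$\Delta E_{D,P}=\lambda_{D\setminus P}^2-\lambda_{T\setminus P}^2\ge0$. At points
of $P$ the sub-mean inequality is trivial. So $\Delta E_{D,P}$ is a positive
measure, and its restriction to $D\setminus K$ is $F_{D,P}\,dA$. This gives
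\eqref{green}.

iii) Fix $w\in\Omega$ and let $\pi_n:\DD\to T\setminus P_n$ be the coverings with
$\pi_n(0)=w$. Then $|\pi_n'(0)|\ge2/\lambda(w)$. Every limit $\pi$ is therefore
non-constant, and it maps $\DD$ into $\Omega$ by Hurwitz's theorem. Hence
$|\pi'(0)|\le2/\lambda(w)$, which proves the first claim. The same argument
applies to $D$ in place of $T$. On $K\cap D$ we use i).
\end{proof}

Each $g\in G$ is an isometry from $D_g\setminus K$ onto $g(D_g)\setminus K$ for
the hyperbolic metrics of these sets. With $g^*\lambda=(\lambda\circ g)|g'|$ this
means
\begin{equation}\label{distort}
\log\frac{g^*\lambda}{\lambda}=E_{D_g}-E_{g(D_g)}\circ g .
\end{equation}
In particular, $\frac12\le g^*\lambda/\lambda\le2$ on
$\frac34\overline D_g\cap V_\delta$ if $\delta$ is small.

\section{Short geodesics}

\subsection{Clusters}

\begin{defi}
A \emph{cluster} is a non-empty set $A$ which is the intersection of $K$ with the
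interior of a piecewise smooth Jordan curve in $\Omega$. Its \emph{length} $|A|$
is the infimum of the hyperbolic lengths of such curves. We set
\[
R(A)=\dist\bigl(A,(K\setminus A)\cup\partial T\bigr),\qquad
Z(A)=\{w: R(A)/8<\dist(w,A)<R(A)/3\}.
\]
\end{defi}

A cluster is compact and open in $K$. By (S1) it has positive diameter, and hence
positive length. The ring $Z(A)$ lies in $\Omega$.

\begin{lem}\label{clusters}
There is $\ell_0>0$ such that the clusters $A$ which meet $K^0$ and have
$|A|<\ell_0$ satisfy the following.
\begin{itemize}
\item[i)] In the definition of $|A|$ it suffices to use curves of diameter at most
$R(A)/10$. In particular, $\diam A\le R(A)/10$.
\item[ii)] $R(A)\to0$ as $|A|\to0$.
\item[iii)] Any two such clusters are nested or disjoint, and $A'\subsetneq A$
implies $\diam A\ge10\diam A'$.
\item[iv)] The rings $Z(A)$ are pairwise disjoint, and $\lambda\ge c/R(A)$ on
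$Z(A)$ for an absolute constant $c>0$.
\end{itemize}
\end{lem}

\begin{proof}
i) By (S1) the surface $\Omega$ has no cusps. So a curve enclosing $A$ is freely
homotopic to a simple closed geodesic $\gamma$ which is not longer and encloses
the same part of $K$. By the collar theorem \cite[\S3.8]{Hub}, $\gamma$ is the
inner boundary of an annulus in $\Omega$ whose modulus tends to infinity as the
length of $\gamma$ tends to zero. An annulus of large modulus contains an
essential round annulus of the same modulus up to an additive constant
\cite[Theorem 2.1]{McM}. Hence $\diam\gamma/R(A)\to0$ with the length of $\gamma$.

ii) Suppose that $|A_n|\to0$ and $R(A_n)\ge r>0$. Then $\diam A_n\to0$, and a
limit point of the sets $A_n\cap K^0$ is isolated in $K$. This contradicts (S1).

iii) If $A'$ meets $A$ and $\diam A'\le\diam A<R(A)$, then $A'\subset A$. If the
inclusion is strict, then $10\diam A'\le R(A')\le\diam A$.

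iv) For disjoint clusters $\dist(A,A')\ge\max(R(A),R(A'))$, so the rings are
disjoint. If $A'\subsetneq A$, then $Z(A')$ lies within $R(A')/3<R(A)/8$ of $A$.
Finally, by ii) the distance $R(A)$ is attained by points $a\in A$ and
$b\in K\setminus A$ when $\ell_0$ is small. Now compare $\lambda$ with the
hyperbolic density of $\C\setminus\{a,b\}$, which is at least $c/|a-b|$ where
$|w-a|\le|a-b|$.
\end{proof}

\subsection{Uniform perfectness}

\begin{prop}\label{dicho}
Either block systems of arbitrarily small mesh exist, or the following holds.
\begin{itemize}
\item[(B)] For every compact $L\subset T$ the injectivity radius of $\Omega$ is
bounded below on $L\setminus K$.
\end{itemize}
\end{prop}

\begin{proof}
Assume that (B) fails. The shortest non-contractible loop through a point is a
Jordan curve. So there are clusters of arbitrarily small length inside a fixed
compact subset of $T$. We increase $s$ so that they meet $K^0$. This is harmless,
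because a fine block system for the new $s$ gives one for the old $s$ after the
superfluous blocks are discarded.

\smallskip\noindent
\emph{Step 1. The changes of length are summable.}
Decrease $\ell_0$ so that, for every cluster $A$ of Lemma \ref{clusters} which
meets $\frac14D_g$, the $R(A)$-neighborhood of $A$ lies in $\frac12D_g$. The
function
\[
H_g=E_{D_g}+E_{g(D_g)}\circ g
\]
is non-negative and subharmonic on $D_g$. By Lemma \ref{compare} and
\eqref{distort} it is $dA$-integrable on $\frac12D_g\setminus K$.

Take $a\in A$ and put $R=R(A)$. The discs of radius $R/50$ centered on the circle
$|w-a|=R/4$ lie in $Z(A)$. The maximum principle, the sub-mean inequality and
Lemma \ref{clusters}\,iv) give
\[
\sup_{|w-a|\le R/4}H_g\le\frac{C}{R^2}\int_{Z(A)}H_g\,dx\,dy
\le C'\int_{Z(A)}H_g\,dA=:\sigma_g(A).
\]
The set $g(A)$ is again a cluster. By Lemma \ref{clusters}\,i) and
\eqref{distort},
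\begin{equation}\label{length}
\log|g(A)|\le\log|A|+\sigma_g(A).
\end{equation}
Since the rings are disjoint, $\sum_{g,A}\sigma_g(A)<\infty$.

\smallskip\noindent
\emph{Step 2. Choice of a level.}
The intervals $[\log|A|,\ \log|A|+\sigma_g(A)]$ have finite total length. So there
are arbitrarily large negative numbers $t<\log\ell_0$ which lie in none of them.
For such $t$ let $\mathcal A_t$ be the family of clusters which meet $K^0$ and
satisfy $\log|A|<t$. It is not empty.

Let $(g,a)$ be an elementary germ with $a\in A\in\mathcal A_t$. By the choice of
$t$ we have $\log|A|+\sigma_g(A)<t$. Hence $g(A)\in\mathcal A_t$ by
\eqref{length}. By (S3), the family $\mathcal A_t$ covers $K^0$.

By Lemma \ref{clusters}\,iii), every member of $\mathcal A_t$ lies in a maximal
one, and the maximal members are disjoint. They are finite in number because
$K^0$ is compact. If $A$ is maximal then so is $g(A)$, as one sees by applying the
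inverse germ. So the maximal members form a block system. Its mesh tends to $0$
as $t\to-\infty$, by Lemma \ref{clusters}\,ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $\M$ is not a solenoid, then (B) holds. Suppose that $a\in K$ and that the
annulus $\{cr\le|w-a|\le r\}$ lies in $\Omega$. Its core circle is
non-contractible in $\Omega$, and its length is at most $2\pi^2/\log(1/c)$. For
$a$ in a compact set and small $c$ and $r$, this contradicts (B).
\end{proof}

\section{Random punctures}

Throughout this section we assume that (B) holds and that $\M$ carries an
invariant measure $\mu$.

\subsection{The expected area density}
For $N\in\mathbb N$ let $P_N\subset K$ be a Poisson point process of intensity
$N\mu$. We realize it as the union of the first $N$ terms of a sequence of
independent processes of intensity $\mu$. Almost surely the sets $P_N$ are finite,
increase with $N$, and have union dense in $K$. Define
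\[
u_N=\frac{\EE\,\lambda_{T\setminus P_N}^2}{\lambda^2}\quad\text{on }\Omega,
\qquad u_N=0\quad\text{on }K .
\]
For $D=D_g$ or $g(D_g)$, put $\Phi_{D,N}=\EE\,F_{D,P_N}+F_{D,K}$. For $g\in G$ and
$w\in D_g\setminus K$ define the \emph{defect}
\[
e_{g,N}(w)=|u_N(g(w))-u_N(w)|+\Bigl|\log\frac{g^*\lambda}{\lambda}(w)\Bigr| .
\]

\begin{lem}\label{density}
\begin{itemize}
\item[i)] $u_N:T\to[0,1]$ is continuous.
\item[ii)] $u_N\to1$ uniformly on compact subsets of $\Omega$.
\item[iii)] $e_{g,N}\le2\,\Phi_{D_g,N}+2\,\Phi_{g(D_g),N}\circ g$.
\end{itemize}
\end{lem}

\begin{proof}
The ratio $\lambda_{T\setminus P_N}/\lambda$ is continuous on $\Omega$ and at most
$1$. It tends to $0$ at every $a\in K\setminus P_N$. A given point $a$ almost
surely does not belong to $P_N$, since $\mu$ has no atoms. So i) follows by
dominated convergence. Part ii) follows from Lemma \ref{compare}\,iii) and Dini's
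theorem.

For iii) consider the local version
$v_D=\EE\,\lambda_{D\setminus P_N}^2/\lambda_{D\setminus K}^2$ of $u_N$. Since $g$
preserves $\mu$, the random sets $g(P_N\cap D_g)$ and $P_N\cap g(D_g)$ have the
same law. Therefore
\[
v_{g(D_g)}\circ g=v_{D_g}.
\]
On the other hand,
\[
v_D-u_N=e^{-2E_D}\,\EE\,F_{D,P_N}-(1-e^{-2E_D})\,u_N ,
\]
so $|v_D-u_N|\le\Phi_{D,N}$. This bounds the first term of $e_{g,N}$. The second
is bounded by \eqref{distort} and $E_D\le\Phi_{D,N}$.
\end{proof}

\subsection{Summability of the defect}

\begin{lem}\label{mean}
Let $L\subset D$ be compact. There are $\rho\in(0,\frac12]$ and $C$, independent
of $N$, such that for all $w\in L\setminus K$ we have $B(w,\rho)\subset D$ and
\[
\Phi_{D,N}(w)\le C\int_{B(w,\rho)}\Phi_{D,N}\,dA .
\]
\end{lem}

\begin{proof}
It suffices to prove this for $F_{D,P}$ with constants independent of $P$. By (B)
we can choose $\rho$ so that the balls $B(w,2\rho)$ are embedded and lie in a
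fixed compact subset of $D$. Use the coordinate on such a ball given by the
covering $\DD\to\Omega$ centered at $w$. Let $m$ be the density of the metric of
$T\setminus P$ in this coordinate, and write $E=E_{D,P}$.

Both $m$ and $E$ are uniformly bounded, by the Schwarz lemma and Lemma
\ref{compare}\,i). Hence $F_{D,P}$ is comparable to $m^2E$. Moreover,
$\Delta E=m^2(e^{2E}-1)=qE$ with $q$ bounded. By Harnack's inequality
$E(w)\le C\inf_{B(w,\rho)}E$. Finally, $m^2$ is subharmonic because $\log m$ is.
So $m^2(w)$ is at most the mean of $m^2$ over $B(w,\rho)$. Multiplying the two
estimates proves the lemma.
\end{proof}

Inequality \eqref{green} bounds the integral of $\Phi_{D,N}$ independently of $N$.
We need to know that none of this mass concentrates on $K$ in the limit.

\begin{lem}\label{tail}
For every compact $L\subset D$
\[
\lim_{\delta\to0}\ \limsup_{N\to\infty}\int_{L\cap V_\delta}\Phi_{D,N}\,dA=0 .
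\]
\end{lem}

\begin{proof}
The term $F_{D,K}$ is integrable, so we only consider $\EE\,F_{D,P_N}$. Choose
$\zeta\in C_c^\infty(D)$ with $\zeta\ge0$ and $\zeta=1$ on $L$. Choose a smooth
function $\chi\ge0$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
\[
\varphi_n=\zeta\cdot\chi(\log\lambda-n)\ \text{ on }\Omega,\qquad
\varphi_n=\zeta\ \text{ on }K.
\]
This function is smooth, since it coincides with $\zeta$ near $K$. It equals $1$
on $L\cap V_\delta$ if $\delta$ is small in terms of $n$.

By (B), a covering $\pi:\DD\to\Omega$ with $\pi(0)\in\operatorname{supp}\zeta$ is
univalent on a disc of fixed radius. Bieberbach's inequality gives
$|\pi''(0)|\le C|\pi'(0)|$, that is, $|\nabla\log\lambda|\le C\lambda$. Together
with $\Delta\log\lambda=\lambda^2$ and $\lambda\ge2$, this shows that
$|\Delta\varphi_n|\le C\lambda^2$ on $\Omega$, with $C$ independent of $n$.

Now apply \eqref{green} to $P_N$ and $\varphi_n$, take expectations, and let
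$N\to\infty$. Lemma \ref{compare}\,i) and iii) allow us to use bounded
convergence. Since $E_D=0$ on $K$, we obtain
\[
\limsup_{N\to\infty}\int_\Omega\varphi_n\,\EE\,F_{D,P_N}\,dA
\le\int_D E_D\,\Delta\varphi_n\,dx\,dy
\le C\int_{\Omega\,\cap\,\operatorname{supp}\zeta\,\cap\,\{\log\lambda\ge n\}}
E_D\,dA .
\]
The right-hand side tends to $0$ as $n\to\infty$, by Lemma \ref{compare}\,ii).
\end{proof}

\begin{defi}
Fix a maximal $\frac1{10}$-separated subset of $(\Omega,d)$. Partition $\Omega$
into \emph{cells} by assigning each point to a nearest point of this subset, the
\emph{center} of the cell. For a cell $Q$ set
\[
e_N(Q)=\sup\bigl\{e_{g,N}(w):\ g\in G,\ w\in\tfrac12D_g\setminus K,\
d(g(w),Q)\le2\bigr\},
\]
where the supremum of the empty set is $0$. Two cells, possibly equal, are
\emph{adjacent} if their distance is less than $1$.
\end{defi}

A cell lies in one component of $\Omega$ and has hyperbolic diameter at most
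$\frac15$. Lifting to the hyperbolic plane shows that a ball of given radius
contains a bounded number of centers. In particular, every cell is adjacent to at
most $C_0$ cells, where $C_0$ is an absolute constant.

\begin{prop}\label{sum}
For every $\eta>0$ there are $\delta>0$ and $N_0$ such that
\[
\sum_{Q\cap V_\delta\ne\emptyset}e_N(Q)<\eta\qquad\text{for all }N\ge N_0 .
\]
\end{prop}

\begin{proof}
Let $Q$ be a cell with center $q$ which meets $V_\delta$. Let $g$ and $w$ be as in
the definition of $e_N(Q)$. Put $L=\frac34\overline D_g$. By $(*)$, for small
$\delta$ we have
\[
B(q,4)\subset g(L\cap V_{\delta'})\cap V_{\delta'}
\quad\text{and}\quad B(w,\tfrac12)\subset L\cap V_{\delta'},
\]
where $\delta'\to0$ as $\delta\to0$. On $L\cap V_{\delta'}$ the map $g$ changes
the metric by a factor between $\frac12$ and $2$. So
$g(B(w,\frac12))\subset B(q,4)$. Lemmas \ref{density}\,iii) and \ref{mean} give
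\[
e_{g,N}(w)\le C\int_{B(q,4)}
\bigl(\Phi_{D_g,N}\circ g^{-1}+\Phi_{g(D_g),N}\bigr)\,dA .
\]
The balls $B(q,4)$ have bounded overlap. Hence the sum in question is at most
\[
C\sum_{g\in G}\Bigl(\int_{\frac34\overline D_g\cap V_{\delta'}}\Phi_{D_g,N}\,dA
+\int_{g(\frac34\overline D_g)\cap V_{\delta'}}\Phi_{g(D_g),N}\,dA\Bigr),
\]
and Lemma \ref{tail} applies.
\end{proof}

\section{The Denjoy--Sacksteder problem}

\subsection{Cantor minimal sets}

\begin{proof}[Proof of Theorem \ref{T2}]
We show that block systems of arbitrarily small mesh exist. By Proposition
\ref{dicho} we may assume (B), so that Section 3 applies.

\smallskip\noindent
\emph{Step 1. Choice of constants.}
Take $\delta$ and $N_0$ from Proposition \ref{sum} for $\eta=1/(5C_0)$. Decrease
$\delta$ so that $g^*\lambda\le2\lambda$ on $\frac12D_g\cap V_\delta$ for all $g$.
Let $\eps>0$ be any number so small that, for every $g$ and every set $O$ of
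diameter less than $\eps$ which meets $K\cap\frac14D_g$,
\[
O\subset\tfrac12D_g,\qquad O\setminus K\subset V_\delta,\qquad
g(O\setminus K)\subset V_\delta .
\]

Since $K$ is totally disconnected, $K^0$ is covered by finitely many disjoint open
sets $O_i\Subset T$ with $\diam O_i<\eps$ and $\partial O_i\cap K=\emptyset$. The
closed hyperbolic $1$-neighborhood of $\bigcup\partial O_i$ is compact in
$\Omega$. By Lemma \ref{density}\,ii) we can fix $N\ge N_0$ such that
$u_N>\frac12$ on it. From now on we omit the index $N$.

\smallskip\noindent
\emph{Step 2. Choice of a level.}
For adjacent cells $Q,Q'$ put
\[
c(Q,Q')=\inf\bigl\{\max\bigl(u(w),u(w'),d(w,w')\bigr):\ w\in Q,\ w'\in Q'\bigr\}.
\]
Consider the intervals $[c(Q,Q')-e(Q),\ c(Q,Q')]$, where $Q$ meets $V_\delta$ and
$Q'$ is adjacent to $Q$. Their total length is at most $C_0\eta=\frac15$. So there
is $t\in(\frac14,\frac12)$ which lies in none of them. For these pairs
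\begin{equation}\label{level}
c(Q,Q')<t+e(Q)\quad\Longrightarrow\quad c(Q,Q')<t .
\end{equation}

\smallskip\noindent
\emph{Step 3. Construction of the blocks.}
The set $W=\{u<t\}$ is an open neighborhood of $K$. A \emph{link} is a pair
$w,w'\in W\setminus K$ with $d(w,w')<t$. Consider the equivalence relation on $W$
generated by the links and by the relation of lying in the same component of $W$.
Its classes are open. We note three facts.

\begin{itemize}
\item[a)] Any two points of $W$ in one cell form a link, since $\frac15<t$.
\item[b)] Two equivalent points of $W\setminus K$ are joined by a chain of links.
Indeed, a closed totally disconnected set does not separate a plane domain. So two
points of $W\setminus K$ in one component of $W$ are joined by a path in
$W\setminus K$.
\item[c)] A class which meets $O_i$ is contained in $O_i$, together with the
shortest geodesics joining the ends of its links. This follows from the choice of
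$N$.
\end{itemize}

We take as blocks the sets $Y\cap K$, where $Y$ runs through the classes meeting
$K^0$. By c) they have diameter less than $\eps$. They are members of open
partitions of the compact sets $K\cap O_i$. Hence they are compact, open in $K$,
and finite in number.

\smallskip\noindent
\emph{Step 4. Invariance.}
Let $(g,a)$ be an elementary germ and let $Y\subset O_i$ be the class of $a$. Take
a link $w,w'$ in $Y$, and let $Q,Q'$ be the cells of $g(w),g(w')$. By Step 1 the
cell $Q$ meets $V_\delta$. The shortest geodesic from $w$ to $w'$ lies in
$\frac12D_g\cap V_\delta$, so its image has length less than $2t<1$. Therefore $Q$
and $Q'$ are adjacent, and $e_g\le e(Q)$ along this geodesic. It follows that
\[
u(g(w)),\ u(g(w'))<t+e(Q),\qquad
d(g(w),g(w'))<t\exp e(Q)\le t+e(Q),
\]
where we used $t\le\frac12$ and $e(Q)\le1$. By \eqref{level} we get $c(Q,Q')<t$.
So some link joins $Q$ to $Q'$. By a), the sets $Q\cap W$ and $Q'\cap W$ are
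non-empty and lie in one class.

Now let $b\in Y\cap K$. Choose $w_0,w_*\in Y\setminus K$ so close to $a,b$ that
$g(w_0),g(w_*)$ lie in the same components of $W$ as $g(a),g(b)$ respectively.
Join $w_0$ to $w_*$ by a chain of links, and apply the preceding paragraph to each
link. We conclude that $g(a)$ and $g(b)$ are equivalent.

Thus $g$ maps the block of $a$ into the block of $g(a)$. The same holds for the
inverse germ. For small $\eps$ the two maps are inverse to each other on these
blocks, so $g$ maps the first block onto the second. We have obtained a block
system of mesh less than $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that no leaf of $\M$ has hyperbolic holonomy. Then $\M$ carries an
invariant measure by \cite[Corollary 1.3]{DK}, and it is a solenoid by Theorem
\ref{T2}. Conversely, a hyperbolic germ or its inverse has a repelling fixed point
in $K$. This point is not isolated in $K$, so the holonomy on $K$ is not
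equicontinuous.
\end{proof}

\subsection{Carpets}

\begin{defi}\label{carpet}
An exceptional minimal set is \emph{of carpet type} if
\begin{itemize}
\item[a)] for each $\eps>0$, every compact subset of $T$ meets only finitely many
components of $\Omega$ of diameter at least $\eps$;
\item[b)] for each component $U$ of $\Omega$, the set $K\cap\partial U$ is nowhere
dense in $K$.
\end{itemize}
\end{defi}

These conditions hold if the transversals of $\M$ are pieces of Sierpi\'nski
carpets or gaskets.

\begin{proof}[Proof of Theorem \ref{T4}]
Suppose that $\M$ carries an invariant measure. By b) the set $K$ is not totally
disconnected, so (B) holds by Proposition \ref{dicho}. Take $\delta$ and $N_0$
from Proposition \ref{sum} for $\eta=\frac14$, and choose $\eps$ as in Step 1
above.

Call a component of $\Omega$ a \emph{hole} if its closure meets $K^0$. The holes
are dense near every point of $K\cap\bigcup sT_j$, so by b) there are infinitely
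many. By a), all but finitely many are \emph{small}, meaning that they have
diameter less than $\eps$. If $U$ is a small hole and $(g,a)$ is an elementary
germ with $a\in\overline U$, then $g(U)$ is a hole. Join $U$ to $g(U)$ by an edge
if $g(U)$ is small too. This defines a graph on the set of small holes.

We claim that its components are finite. Fix a small hole $U_0$, and choose
$N\ge N_0$ with $\sup_{U_0}u_N>\frac12$. For an edge from $U$ to $U'$ we have
\[
\sup_{U'}u_N\ge\sup_Uu_N-\sum_{Q\subset U'}e_N(Q).
\]
Summing along a simple path from $U_0$, we find that $\sup_Uu_N>\frac14$ for all
$U$ in the component of $U_0$. But $u_N$ is continuous and vanishes on $K$. So the
diameters of these holes are bounded below, and the claim follows from a).

The graph therefore has infinitely many components. Only finitely many small holes
are mapped by elements of $G$ to holes that are not small. Hence some component
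$\{U_1,\dots,U_k\}$ contains none of them. The set $K^0\cap\bigcup\overline U_i$
is then non-empty, closed and invariant. By (S3) it equals $K^0$, which
contradicts b). The last assertion of the theorem follows from
\cite[Corollary 1.3]{DK}.
\end{proof}

\subsection{Univalent maps and the existence of solenoids}

\begin{cor}\label{odo}
A minimal homeomorphism of a Cantor set is conjugate to $f|_K$, for some Cantor
set $K\subset\C$ and some $f$ univalent near $K$ with $f(K)=K$, if and only if it
is an odometer.
\end{cor}

\begin{proof}
Given $f$ and $K$, we may assume $K\subset T=\DD$. Put $K^0=K$ and call the germs
of $f^{\pm1}$ at points of $K$ elementary. Properties (S1)--(S3) hold and an
invariant measure exists, so the proof of Theorem \ref{T2} applies. Thus $f|_K$
permutes arbitrarily fine clopen partitions. Being minimal, it is an odometer.

For the converse we use a cascade of satellite bifurcations, an idea due to Douady
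(see \cite{So}). An odometer is the inverse limit of cyclic permutations of orders
$1=Q_0\mid Q_1\mid Q_2\mid\cdots$. By passing to a subsequence as we go, we can
make each ratio $Q_{n+1}/Q_n\ge2$ as large as we wish. Start with
\[
f_0(z)=e^{2\pi i/Q_1}z+z^2/10,\qquad \Gamma_0=\{0\}.
\]
Suppose that the non-linear polynomial $f_n$ has cycles
$\Gamma_0,\dots,\Gamma_n\subset\frac12\DD$, where $\Gamma_n$ has period $Q_n$ and
multiplier $e^{2\pi iQ_n/Q_{n+1}}$. Take a polynomial $p$ which vanishes on these
cycles and whose derivative is non-zero at exactly one point of $\Gamma_n$.

For $\tau=0$ the points of $\Gamma_n$ are multiple fixed points of the
$Q_{n+1}$-th iterate of $f_n+\tau p$. For small $\tau\ne0$ they are simple. So
another cycle $\Gamma_{n+1}$ branches off from $\Gamma_n$. Its exact period is
$Q_{n+1}$, because the points of $\Gamma_n$ are simple fixed points of the iterates
of $f_n$ of orders $jQ_n<Q_{n+1}$.

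The multiplier of $\Gamma_{n+1}$ is a holomorphic function of a root of $\tau$,
with value $1$ at $0$. If this function is non-constant, it takes the value
$e^{2\pi i/q}$ at a small $\tau\ne0$ for every large $q$. If it is constant, fix a
small $\tau\ne0$. For large $q$ the value $e^{2\pi i/q}$ is then reached by adding
a small polynomial which vanishes on $\Gamma_0,\dots,\Gamma_{n+1}$. Taking
$q=Q_{n+2}/Q_{n+1}$ defines $f_{n+1}$.

Make the perturbations so small that $f_n\to f$ on $\DD$ with
$|f'-e^{2\pi i/Q_1}|<1$. Then $f$ is univalent, and every $\Gamma_n$ is a cycle of
$f$. Make them also so small that each point of $\Gamma_{n+1}$ lies within
$\eps_n$ of its parent in $\Gamma_n$, where $\eps_{n}\le\eps_{n-1}/10$ and
$10\eps_n$ is less than the spacing of $\Gamma_n$. Then passage to the limit
embeds $\varprojlim\Gamma_n$ in $\DD$ and conjugates the odometer to $f$.
\end{proof}

Extend $f$ from a neighborhood of $\frac12\overline\DD$ to a diffeomorphism of the
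plane and suspend it. Near the suspended Cantor set the flow is transversely
holomorphic. So solenoids do occur on open $3$-manifolds, and the conclusion of
Theorem \ref{T2} cannot be strengthened to non-existence.

On closed manifolds Ghys's conjecture predicts more, because the leaf closures of
a Riemannian foliation are submanifolds. By Theorem \ref{T2}, for measures
supported on a transversely Cantor minimal set the conjecture is equivalent to a
negative answer to the following question, which we leave open.

\begin{question}
Can a solenoid be a minimal set of a transversely holomorphic foliation of complex
codimension one on a closed manifold?
\end{question}

\tableofcontents
\end{document}
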